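\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[scale=0.8]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cP}{\mathcal P}\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cF}{\mathcal F}
\newcommand{\sG}{\mathsf G}\newcommand{\fB}{\mathfrak B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
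\DeclareMathOperator{\Deg}{Deg}\DeclareMathOperator{\diag}{diag}

\title[Anderson localisation by topological disorder]
{Anderson localisation by topological disorder on the Poisson--Delaunay graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Anderson localisation for the adjacency operator and the graph
Laplacian of the Poisson--Delaunay graph in every dimension $d\ge2$. The
edges have unit weight and no potential is added, so the connectivity is
the only source of disorder. For a constant $E_0=E_0(d)$, the spectrum
outside $[-E_0,E_0]$ is almost surely pure point. This covers both tails
of the adjacency spectrum and the upper tail of the Laplacian spectrum,
all of which are unbounded. The eigenspace at energy $E$ has a basis
decaying exponentially at rate at least $c\log|E|$, and strong dynamical
localisation holds on the whole of each tail. We obtain corresponding
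bounds for the tail modes of large periodic samples. The proof uses no
Wegner estimate. Replacing a vertex by a tiny cluster gives a monotone
perturbation. Random perturbations of this kind close the gap between
Dirichlet and Neumann eigenvalue counts around each resonance, and the
energy is then eliminated by comparing endpoints of intervals.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
In an amorphous solid or a foam, the number of neighbours changes from
site to site even when all sites and bonds are alike. The usual model of
this \emph{topological disorder} is the Delaunay graph of a Poisson point
process, also called the random Voronoi--Delaunay lattice; see
\cite{CFL,OBSC}. We show that this disorder is by itself enough to produce
Anderson localisation \cite{An} at all sufficiently large energies.

For random potentials with a regular distribution, localisation follows
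from multiscale analysis \cite{FS,DK} or fractional moments \cite{AM}.
Singular distributions need further input. Bourgain and Kenig \cite{BK}
treated continuum Bernoulli potentials, and Germinet, Hislop, and Klein
\cite{GHK} extended their method to Poisson potentials. On $\Z^d$, edge
localisation for Bernoulli potentials was proved in \cite{DS} for $d=2$,
in \cite{LZ} for $d=3$, and recently by Li, Liu, and Zhang \cite{LLZ} in
all dimensions. These proofs rest on unique continuation principles that
use the geometry of $\R^d$ or $\Z^d$. The results of \cite{SWZ} on
irregular graphs, and the preprint \cite{OAI} on the full spectrum of the
planar Anderson model, also assume an independent random potential.

For the Poisson--Delaunay graph the evidence has been numerical. Grimm,
R\"omer, and Schliecker \cite{GRS} studied level statistics on related
planar tessellations, and Rivin \cite{Riv} reported experiments on
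eigenvectors of Delaunay triangulations. Puschmann, Cain, Schreiber, and
Vojta \cite{PCSV} found that all states of the adjacency operator appear
localised for $d=2$, whereas for $d=3$ localised states occupy the two
spectral tails. The closest rigorous results concern Erd\H os--R\'enyi
graphs, where vertices of large degree carry localised eigenvectors. Alt,
Ducatez, and Knowles \cite{ADK} prove localisation in a spectral region
when the mean degree diverges, and Hiesmayr and McKenzie \cite{HM} treat
the extreme eigenvectors at constant mean degree. Both works use
independent edges and a locally tree-like structure. We know of no earlier
proof of localisation on an energy interval for the Poisson--Delaunay
graph.

Let $d\ge2$, let $\cP$ be a homogeneous Poisson process in $\R^d$, and
write $x\sim y$ for adjacency in its Delaunay graph. On $\ell^2(\cP)$ we
consider
\begin{equation}\label{eq:H}
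 H=\alpha\Deg+\beta A,\qquad
 (H\psi)(x)=\alpha\deg(x)\psi(x)+\beta\sum_{y\sim x}\psi(y),
\end{equation}
with $\alpha\in\{0,1\}$ and $\beta\in\{-1,1\}$. The four choices give the
adjacency operator $A$, its negative, the Laplacian, and the signless
Laplacian. Each has spectrum unbounded above, by
Proposition~\ref{prop:sa}.

Theorem~\ref{thm:main} proves that the spectrum of $H$ in $(E_0,\infty)$
is almost surely pure point. More precisely, outside an event of
probability $\exp(-r^\zeta)$, the eigenfunction correlator between two
unit cells at distance $r$ is at most $E^{-cr}$ on $(E,\infty)$,
simultaneously for all $E\ge E_0$. This gives exponentially decaying
eigenbases and strong dynamical localisation. Taking $H=A$ and $H=-A$
confirms localisation far out in both of the tails observed in
\cite{PCSV}. Theorem~\ref{thm:torus} gives simultaneous bounds for the
periodic samples used in such computations.

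Two features separate the problem from that of a Bernoulli potential.
Inserting a point deletes some edges while creating others, so there is no
evident monotone parameter. Moreover, we cannot exclude finitely supported
eigenfunctions. These would create atoms in the density of states and
contradict a Wegner estimate.

For the first difficulty we replace a vertex by a tiny convex cluster. At
large energy this is a definite perturbation on the neighbours of the
vertex, and conditioning turns such replacements into independent
switches. A reduction of Poisson disorder to Bernoulli variables on a fine
grid was used for potentials in \cite{GHK}. For the second difficulty we
measure a resonant region by the difference between its Neumann and
Dirichlet eigenvalue counts. This index is subadditive and ignores
eigenfunctions that are not coupled to the exterior. Revealing a shell of
switches lowers it with probability bounded below. The idea of moving
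resonances shell by shell with Schur complements comes from Imbrie's work
on discrete potentials \cite{Im}; see also \cite{LSZ}. The treatment of
sparse defects follows the multiscale tradition of \cite{FS,Ga}.

Two further steps complete the proof. Values inside a resonant region are
controlled using the integrality of $H$, through the determinant argument
familiar from L\"uck's approximation theorem \cite{Lu}. Finally, the bad
energies of a box form polynomially many intervals, as in the
semi-algebraic method of \cite{BGS}. Two such sets can meet only if a left
endpoint of one falls in the other. This replaces the eigenvalue
concentration bounds used in \cite{ETV,Ch} to pass from fixed to variable
energy.

The argument has three parts. Part~\ref{part:graph} describes the
operators and constructs the switches. Part~\ref{part:fixed} proves decay
of the Green's function at a fixed energy. Part~\ref{part:loc} deduces
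localisation for the infinite graph and for finite samples.

\part{The random graph}\label{part:graph}

\section{The Poisson--Delaunay operators}
We write $|x|$ for the Euclidean norm and $|x|_\infty$ for the maximum
norm. For a real symmetric matrix $T$, let $T_X$ be its principal
submatrix on $X$ and $\nu(T)$ its number of negative eigenvalues.
Constants depend only on $d$ unless stated otherwise. The parameters
introduced below are chosen in the order
$\delta,\rho,\varepsilon,(M,p),\ell_0,E_0$.

\subsection{Geometry and normalisation}
Distinct points $x,y$ of a locally finite set $\xi\subset\R^d$ are
\emph{adjacent} if some closed ball has them on its boundary and contains
no other point of $\xi$. We call such a ball a \emph{witness}. We shall
repeatedly use that a ball of radius at least $r$ contains a ball of
radius $r$ through any given one of its points.

Almost surely the Voronoi regions of $\cP$ are bounded polytopes, and two
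of them meet only if their points $x,y$ are adjacent. In that case they
share a facet $F_{xy}$, and each point of its relative interior is the
centre of a witness; see \cite{OBSC}. Dilation does not change the graph.
We may therefore fix the intensity $\rho$ to be a large constant, chosen
in Lemma~\ref{lem:stable}. Another intensity only changes the unit of
length.

The \emph{cell} $z\in\Z^d$ is the cube $z+[0,1)^d$, and $z(x)$ is the cell
containing $x$. Distances between cells are taken in the maximum norm. The
set of cells within distance $r$ of $Z\subset\Z^d$ is $B_r(Z)$. A
\emph{chain} is a sequence of cells whose steps have length at most $10$.
\emph{Components} of subsets of $\Z^d$ are defined by chains, so distinct
components are more than $10$ apart.

\subsection{Green's functions and correlators}
Put $\Lambda_L=[-L,L+1)^d$ for $L\in\mathbb N$. For a box $\Lambda$, let
$H_\Lambda$ be the principal submatrix of $H$ on $\cP\cap\Lambda$, and set
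\[
 G_\Lambda(x,y;E)=(E-H_\Lambda)^{-1}(x,y).
\]
Since $H_\Lambda$ has integer entries, the inverse exists for every
transcendental $E$. Define the correlator
\begin{equation}\label{eq:Q}
 Q(x,y;E)=\sup\bigl\{|\ip{\delta_x}{f(H)\delta_y}|:
          f\in C_c((E,\infty)),\ |f|\le1\bigr\}.
\end{equation}
This is the total variation of a spectral measure on $(E,\infty)$. It
therefore also bounds the same matrix element for every Borel function
with $|f|\le\one_{(E,\infty)}$.

\begin{table}[ht]\centering\small
\begin{tabular}{@{}ll@{}}\toprule
Notation & Meaning\\\midrule
$\cD,\ \cS,\ \sigma_v$ & Defect cells, switches, state of a switch\\
$V,\ V_v$ & Points outside the switches, neighbours of the switch $v$\\
$K$ & Schur complement of $E-H_\Lambda$ onto $V$\\
$n(X)$ & Resonance index of $X\subset V$\\
$X(Z)$ & Vertices whose rows are fixed by the switches in $Z$\\
$\cZ_j,\ \cC_j,\ \cO_j$ & Revealed, closed, and open cells at scale $\ell_j$\\
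\bottomrule\end{tabular}
\vspace{2mm}\caption{Notation of Sections~\ref{sec:switch}--\ref{sec:green}.}
\end{table}

\subsection{Self-adjointness and the spectral tails}
We first check that $H$ is well defined and has spectrum in the region
under study.

\begin{proposition}\label{prop:sa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported
functions, and its spectrum is unbounded above.
\end{proposition}
\begin{proof}
By the Borel--Cantelli lemma, almost surely the witnesses at $x$ have
radius $O(\log(2+|x|))$, and $\deg x=O(\log^d(2+|x|))$. Hence
$\|H^n\delta_x\|\le(C_x\log^d(2+n))^n$. Each $\delta_x$ is thus an
analytic vector, and Nelson's theorem \cite[Theorem~X.39]{RS} gives
essential self-adjointness.

Fix distinct points $y_1,\dots,y_k$ on the unit sphere. Enlarge them to a
finite subset $\Pi$ of the sphere that meets the interior of every cap
containing two of the $y_i$. Consider a configuration whose points within
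distance $2$ of the origin are $\{0\}\cup\Pi$. The ball with diameter
$[0,y_i]$ is a witness, so $0\sim y_i$. Every ball or half-space with two
of the $y_i$ on its boundary contains $0$ or a point of $\Pi$ in its
interior, so the $y_i$ are pairwise nonadjacent. By compactness both facts
survive small perturbations. An induced star with $k$ leaves therefore
occurs somewhere, almost surely. The vector
$\psi=\delta_0+\beta k^{-1/2}\sum_i\delta_{y_i}$ on this star satisfies
$\ip\psi{H\psi}\ge\sqrt k\,\|\psi\|^2$.
\end{proof}

\section{Local modifications of the graph}\label{sec:switch}
We construct a monotone local modification and use it to represent
$H_\Lambda$ by independent binary variables.

\subsection{Stable cells}
Let $\varepsilon$ be a negative power of $2$ with
$\sqrt d\,\varepsilon<1/20$. A \emph{pixel} is a half-open dyadic cube of
side $\varepsilon$. The \emph{content} of a pixel $v$ is $\xi\cap v$. The
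pixel is \emph{occupied} if its content is nonempty, and \emph{simple} if
its content is a single point. The \emph{pattern} of $\xi$ is the set of
occupied pixels.

\begin{definition}\label{def:stable}
A cell $z$ is \emph{stable} for a given pattern if
\begin{enumerate}[label=(S\arabic*),start=0]
\item every closed ball of radius $1/10$ meeting $z$ contains an occupied
pixel in its interior,
\end{enumerate}
and if the following data exist for each occupied pixel $v$ in $z$: a set
$\cN(v)$ of other occupied pixels, an integer $k\ge2$, a nonempty open set
$\cU_v$ of $k$-point subsets of $v$, and a graph $\Gamma_v$ on
$\{1,\dots,k\}\cup\cN(v)$. They must satisfy the conditions below for
every $\xi$ with the given pattern in $B_1(z)$.
\begin{enumerate}[label=(S\arabic*)]
\item Every neighbour of a point of $\xi\cap v$ lies in $v$ or in a pixel
of $\cN(v)$. If $v$ and $u\in\cN(v)$ are both simple, their points are
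adjacent.
\item If $\xi\cap v\in\cU_v$ and all pixels of $\cN(v)$ are simple, the
edges meeting $\xi\cap v$ are those of $\Gamma_v$, for a numbering that
depends only on $\xi\cap v$. In $\Gamma_v$, each $u\in\cN(v)$ has at least
$|\cN(v)|+2$ neighbours in $\{1,\dots,k\}$ that are adjacent to no other
element of $\cN(v)$.
\end{enumerate}
\end{definition}

By (S0), a witness meeting a stable cell has radius less than $1/10$. In
particular, the pixels of $\cN(v)$ are within distance $1/5$ of $v$.
Applying (S1) to a configuration of simple pixels shows that
$u\in\cN(v)$ is a symmetric relation on the pixels of stable cells.
Stability depends only on the pattern in $B_1(z)$. There are finitely many
such patterns up to translation, and we fix the data once for each.

\begin{lemma}\label{lem:stable}
For every $\delta>0$ one can choose $\rho$ and then $\varepsilon$ so that,
with probability at least $1-\delta$, a given cell is stable and all its
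occupied pixels are simple. One may also require that an occupied pixel be
simple with probability at least $1/2$.
\end{lemma}
\begin{proof}
Choose $\rho$ so that, with probability at least $1-\delta/2$, every ball
of radius $1/20$ centred within distance $1/5$ of the cell $z$ contains a
point of $\cP$. For small $\varepsilon$ the points of $\cP$ in $B_1(z)$
occupy distinct pixels. It thus suffices to show that, almost surely on
this event, $z$ is stable for all small $\varepsilon$.

Condition (S0) is immediate. A configuration $\xi$ with the same pattern
in $B_1(z)$ replaces each point of $\cP$ there by a nonempty cluster in
its pixel. Fix $x\in\cP$ in the cell $z$. Let $v$ be its pixel, and let
$\cN(v)$ consist of the pixels of its neighbours.

\emph{Step 1: condition \textup{(S1)}.}
By (S0), the witnesses at points of $v$ have bounded centres. If the
clusters of $x$ and $y\ne x$ are joined along a sequence
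$\varepsilon\to0$, a limit of these centres lies in the Voronoi regions of
both $x$ and $y$. Hence $x\sim y$. Conversely, let $x\sim y$, and let $c$
lie in the relative interior of $F_{xy}$. If both clusters are single
points and $\varepsilon$ is small, a point of their bisector near $c$ is
the centre of a witness.

\emph{Step 2: the shape of the cluster.}
For $y\sim x$, let $\mathcal K_y$ be the closed cone generated by
$F_{xy}-x$. Its interior is nonempty and disjoint from the other cones.
For a $k$-tuple $\pi$ of distinct points, put
\[
 C_i(\pi)=\{e\in\R^d:e\cdot\pi_i\ge e\cdot\pi_j\text{ for all }j\}.
\]
Say that $i$ \emph{sees} $y$ if some $e$ in the interior of $\mathcal K_y$
satisfies $e\cdot\pi_i>e\cdot\pi_j$ for all $j\ne i$.

Start with a finite subset of the unit sphere so dense that, for each
$y\sim x$, at least $\deg x+2$ of the sets $C_i\setminus\{0\}$ lie in the
interior of $\mathcal K_y$. Each of these indices sees $y$ and no other
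neighbour. By compactness this remains true in an open neighbourhood of
the tuple. The relations ``$i$ sees $y$'' and ``$\pi_i\sim\pi_j$ in the
Delaunay graph of $\pi$'' are open conditions. Choose $\pi$ in this
neighbourhood so that the total number of these relations is maximal. They
are then constant near $\pi$, and we take them as the edges of $\Gamma_v$.
Moreover,
\begin{equation}\label{eq:sees}
 C_i(\pi)\cap\mathcal K_y\ne\{0\}\quad\Longrightarrow\quad i\text{ sees }y.
\end{equation}
Indeed, let $e\ne0$ lie in the intersection. Replacing $\pi_i$ by
$\pi_i+\tau e$, with small $\tau>0$, makes the inequalities strict at $e$,
hence at nearby interior points of $\mathcal K_y$. Local constancy gives
\eqref{eq:sees}.

\emph{Step 3: condition \textup{(S2)}.}
Let $\cU_v$ consist of the sets $b+t\pi'$ contained in the interior of
$v$, where $b\in\R^d$, $t>0$, and $\pi'$ lies in a small neighbourhood of
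$\pi$. It suffices to verify (S2) eventually along any sequence with
$\varepsilon\to0$ and $\pi'\to\pi$. Then $t\to0$ and $b\to x$.

An edge inside the cluster is an edge of the Delaunay graph of $\pi'$.
Conversely, a witness for $\pi_i\sim\pi_j$ persists for $\pi'$. After
scaling it has radius $O(t)$, so it misses the other clusters.

For the remaining edges, note that for bounded $c$
\[
 |c-b-t\pi_i'|^2=|c-b|^2-2t(c-b)\cdot\pi_i'+O(t^2).
\]
Let $y'$ be the single point replacing $y\sim x$. If $b+t\pi_i'$ is
adjacent to $y'$ along a subsequence, a limit $c$ of the witness centres
lies in $F_{xy}$, and the expansion gives $c-x\in C_i(\pi)$. By
\eqref{eq:sees}, $i$ sees $y$. Conversely, if $i$ sees $y$, scale $e$ so
that $c=x+e$ lies in the relative interior of $F_{xy}$. By the expansion,
a point near $c$ equidistant from $b+t\pi_i'$ and $y'$ is the centre of a
witness.
\end{proof}

\subsection{Reduction to independent switches}
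Fix $\delta=\delta(d)$ so small that
\begin{equation}\label{eq:delta}
 21^d\,(5^d\delta)^{13^{-d}}\le e^{-1},
\end{equation}
and take $\rho,\varepsilon$ from Lemma~\ref{lem:stable}. Let $\cD'$ be the
$2$-neighbourhood of the set of cells that are unstable or contain a pixel
with several points. The event $\{z\in\cD'\}$ depends only on $\cP$ in
$B_3(z)$ and has probability at most $5^d\delta$.

\begin{proposition}\label{prop:reduction}
There are $M,E_1\ge1$ and $p\in(0,1/2]$ with the following property. For
each box $\Lambda=\Lambda_L$ there are a $\sigma$-algebra $\cG$, a set of
cells $\cD\subset\cD'$, a set $\cS$ of pixels in stable cells of
$\Lambda$, called \emph{switches}, and variables $\sigma_v\in\{0,1\}$,
$v\in\cS$. Let $V$ be the set of points of $\cP\cap\Lambda$ outside the
switches, and $V_v$ the set of points of $V$ in the pixels of $\cN(v)$.
Call a point \emph{exposed} if it belongs to some $V_v$. Call two distinct
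points of $V$ \emph{linked} if they are adjacent or belong to a common
$V_v$. Then $\cD,\cS,V$, the sets $V_v$, and the links are
$\cG$-measurable, and the following hold.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Given $\cG$, the $\sigma_v$ are independent and
$p\le\PP\{\sigma_v=1\mid\cG\}\le1/2$.
\item If $u\in V_v$, the cells of $u$ and $v$ are at distance at most $1$.
Every point of $V$ outside the cells of $\cD$ is exposed. If two adjacent
or linked points lie in cells at distance greater than $1$, neither is
exposed and both cells belong to one component of $\cD$.
\item For transcendental $E\ge E_1$, the Schur complement of $E-H_\Lambda$
onto $V$ is
\[
 K=K_0-\sum_{v\in\cS}\sigma_v\Delta_v,\qquad
 \Delta_v\ge E^{-1}\one_{V_v},
\]
where $K_0$ and $\Delta_v$ are $\cG$-measurable and $\Delta_v$ is
supported on $V_v\times V_v$. The off-diagonal entries of $K$ are at most
$2$ in modulus and vanish between unlinked points. Every principal
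submatrix of $K$ is invertible.
\item A cell contains at most $M$ exposed points. An exposed point $u$ has
at most $M$ links, and $|K_{uu}-E|\le M$. Any other $u\in V$ has at most
$\deg u$ links, and $K_{uu}=E-\alpha\deg u$.
\item If $x,y\in\cP\cap\Lambda$ lie in different cells, then
$|G_\Lambda(x,y;E)|\le\max|K^{-1}(u,u')|$. The maximum is over $u,u'\in V$
in $B_1(z(x))$ and $B_1(z(y))$, respectively, and is zero if there are no
such points.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: conditioning.}
Reveal the pattern of $\cP$. The contents of the occupied pixels are then
independent. By a fixed rule, choose a maximal set $\cS_0$ of occupied
pixels in stable cells of $\Lambda$ such that $u\notin\cN(v)$ for all
$u,v\in\cS_0$. Call $v\in\cS_0$ \emph{ordinary} if it is simple or its
content is in $\cU_v$. Reveal which pixels of $\cS_0$ are ordinary, and
reveal the contents of all remaining pixels.

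Call a cell \emph{bad} if it is unstable, or if it contains a pixel with
several points that is not an ordinary element of $\cS_0$. Let $\cD$ be
the $2$-neighbourhood of the bad cells. Let $\cS$ consist of the elements
of $\cS_0$ whose cells are at distance at least $2$ from all bad cells.
Reveal the contents outside $\cS$, and let $\cG$ be the information
obtained. Put $\sigma_v=0$ if $v\in\cS$ is simple, and $\sigma_v=1$
otherwise.

Given $\cG$, the contents of the switches are independent, each being
conditioned only to be ordinary. Each $\cU_v$ has positive probability,
and only finitely many of these sets occur up to translation. This proves
(P1).

\emph{Step 2: the graph.}
Let $v$ be a switch. The pixels of $\cN(v)$ lie in cells that are not bad
and do not belong to $\cS_0$, so they are simple. By (S1) and (S2), the
edges meeting $v$ are determined by $\sigma_v$, up to numbering, and no
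edge joins two switches.

The other edges do not depend on the contents of the switches. Indeed,
suppose that changing these contents destroys an edge $xy$ between
revealed points. Its witness then meets a switch $v$, so $x$ and $y$ are
within distance $1/5$ of $v$. Their pixels $u,u'$, and all pixels of
$\cN(u)\cup\cN(u')$, lie in $B_1(z(v))$, where no cell is bad. If $u$ and
$u'$ are simple, (S1) determines whether $x\sim y$. Otherwise one of them,
say $u$, is an element of $\cS_0$ with content in $\cU_u$. The pixels of
$\cN(u)$ are then simple, and (S2) determines whether $x\sim y$. Either
case is a contradiction.

Let a point of $V$ lie outside $\cD$. Its pixel is not in $\cS_0$, since
it would then be a switch. By maximality, the pixel belongs to $\cN(v)$
for some $v\in\cS_0$. The cell of $v$ is at distance at least $2$ from the
bad cells, so $v\in\cS$ and the point is exposed. By (S0), every cell met
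by an edge of length greater than $1/5$ is unstable. Exposed points lie in
stable cells, and two points of $V_v$ are at distance less than $1$. This
proves (P2).

If $u\in V_v$, all points adjacent or linked to $u$ lie in $B_1(z(v))$.
The number of points in a cell that is not bad is bounded by a constant.
This gives the cardinality bounds in (P4).

\emph{Step 3: the Schur complement.}
For a switch $v$, let $H_v$ be the block of $H$ on its content. Let $W$ be
the $0$--$1$ adjacency matrix between that content and $V_v$. Both have
bounded size and entries. The contribution of $v$ to $K$ is
\[
 -\alpha\diag(W^{\mathsf T}\one)-W^{\mathsf T}(E-H_v)^{-1}W .
\]
If $\sigma_v=0$, then $W$ is a single row of ones. Let $J$ be the all-ones
matrix on $V_v$, and now let $W$ refer to $\sigma_v=1$. Then
\[
 \Delta_v=\alpha\diag(W^{\mathsf T}\one-\one)
          +E^{-1}(W^{\mathsf T}W-J)+O(E^{-2}).
\]
By (S2), the first term is nonnegative and
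$W^{\mathsf T}W\ge(|\cN(v)|+2)\Id$. Since $J\le|\cN(v)|\Id$, we obtain
$\Delta_v\ge E^{-1}\one_{V_v}$ for large $E$.

The terms $W^{\mathsf T}(E-H_v)^{-1}W$ are $O(E^{-1})$, which gives the
bounds on the entries of $K$. Each principal minor of $K$ is a rational
function of $E$ with rational coefficients. It is not identically zero,
because $K/E\to\Id$ as $E\to\infty$. Hence it does not vanish at
transcendental $E$.

Finally, $G_\Lambda=K^{-1}$ on $V\times V$. The remaining entries in (P5)
are obtained by multiplying $K^{-1}$ on one or both sides by matrices
$\beta(E-H_v)^{-1}W$ or their transposes. These matrices have absolute row
sums at most $1$ for large $E$.
\end{proof}

\part{Estimates at fixed energy}\label{part:fixed}
Throughout this part, $\Lambda=\Lambda_L$ and the notation is that of
Proposition~\ref{prop:reduction}. The energy $E$ is transcendental and
satisfies $E\ge E_0\ge\max\{E_1,(11M)^4\}$. No constant depends on $E$ or
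$L$.

\section{Removal of resonances}\label{sec:index}
We attach an integer to each set of vertices and show that a shell of
unrevealed switches lowers it with probability bounded below.

\subsection{The resonance index}
For $X\subset V$, let $\partial X$ be the set of points of $V\setminus X$
linked to $X$. Let $D_X$ be the diagonal matrix on $X$ that counts the
links to $V\setminus X$. Define
\[
 K_X^\pm=K_X\pm\sqrt E\,D_X,\qquad
 n(X)=\nu(K_X^-)-\nu(K_X^+),\qquad
 \sG_X=D_X^{1/2}K_X^{-1}D_X^{1/2}.
\]
The matrices $K_X^-$ and $K_X^+$ play the roles of Neumann and Dirichlet
restrictions.

\begin{lemma}\label{lem:index}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $X$ and $X'$ are disjoint, then $n(X\cup X')\le n(X)+n(X')$.
Equality holds if no link joins them.
\item Exactly $n(X)$ eigenvalues of $\sG_X$ lie outside
$(-E^{-1/2},E^{-1/2}]$.
\item If $u$ is exposed, then $n(\{u\})=0$.
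\end{enumerate}
\end{lemma}
\begin{proof}
The off-diagonal entries of $K$ are at most $2\le\sqrt E$ in modulus.
Hence
\[
 K^-_{X\cup X'}\ge K_X^-\oplus K_{X'}^-,\qquad
 K^+_{X\cup X'}\le K_X^+\oplus K_{X'}^+,
\]
with equality if there are no links between $X$ and $X'$. This proves (i).

For $t\ne0$, take the two Schur complements of the block matrix with
diagonal blocks $K_X$ and $t^{-1}\Id$ and off-diagonal blocks $D_X^{1/2}$.
Additivity of inertia gives
\[
 \nu(K_X)+\nu(t^{-1}-\sG_X)=\nu(t^{-1}\Id)+\nu(K_X-tD_X).
\]
Subtracting the identities for $t=\pm\sqrt E$ proves (ii). For (iii), use
$K^-_{\{u\}}\ge E-M-M\sqrt E>0$.
\end{proof}

\subsection{Clusters and their growth}
The \emph{footprint} of an exposed point $u$ is the set of cells of the
switches $v$ with $u\in V_v$. The footprint of any other point of $V$ is
$\{z(u)\}$. For $Z\subset\Z^d$, let $X(Z)$ be the set of points whose
footprint is contained in $Z$. These points lie in $B_1(Z)$. By (P3),
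their rows in $K$ depend only on $\cG$ and the switches in $Z$. The same
is therefore true of $n(X(Z))$.

Given a set of cells $\cZ\supset\cD$, call the points of
$V\setminus X(\cZ)$ \emph{free}.

\begin{lemma}\label{lem:clusters}
Let $\cZ\supset\cD$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $X(\cZ)$ is the disjoint union of the sets $X(Z)$ over the
components $Z$ of $\cZ$. No link joins two of these sets.
\item Every free point belongs to $V_v$ for a switch $v$ outside $\cZ$.
\item If $Z$ is a union of components of $\cZ$, the points of
$\partial X(Z)$ are free, lie in $B_2(Z)$, and belong to $X(B_3(Z))$.
\end{enumerate}
\end{lemma}
\begin{proof}
A footprint has diameter at most $2$. By (P2), the footprints of two
linked points are within distance $3$, or lie in one component of $\cD$.
This proves (i). A point that is not exposed has its footprint in $\cD$,
which gives (ii). By (i), the points of $\partial X(Z)$ are free. They are
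therefore exposed, and (P2) gives the rest of (iii).
\end{proof}

Let $Z_0$ be a union of components of $\cZ$. A \emph{growth step} replaces
$Z_i$ by
\[
 Z_{i+1}=B_3(Z_i)\cup\bigcup\{Z':Z'\text{ a component of }\cZ
                 \text{ within distance $10$ of }B_3(Z_i)\}.
\]
Each $Z_i$ is a union of components of $\cZ\cup Z_i$. Applying
Lemma~\ref{lem:clusters} to this set gives
\begin{equation}\label{eq:layers}
 X(Z_i)\cup\partial X(Z_i)\subset X(Z_{i+1}).
\end{equation}

\subsection{The effect of one shell}
The next proposition takes the place of a Wegner estimate.

\begin{proposition}\label{prop:shell}
Let $\cZ\supset\cD$, and fix $\cG$ and the states of the switches in
$\cZ$. Let the other switches be independent, with laws as in
\textup{(P1)}. Let $Z_0$ be a union of components of $\cZ$, and put
$X=X(Z_0)$. Suppose that $w\ge8+\log_2(1+|\partial X|)$ is an integer, and
that $n(X(Z'))=0$ for every component $Z'$ of $\cZ$ contained in
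$Z_w\setminus Z_0$. Then
\[
 n(X(Z_w))\le n(X).
\]
If $n(X)>0$, the inequality is strict with probability at least $p/5$.
\end{proposition}
\begin{proof}
Put $k=n(X)$ and $X'=X(Z_{w-1})\cup\partial X(Z_{w-1})$. Both
$X'\setminus X$ and $X(Z_w)\setminus X'$ are disjoint unions of free
points and sets $X(Z')$ of index zero. Lemma~\ref{lem:index} gives
$n(X(Z_w))\le n(X')\le k$. It remains to bound the probability that
$n(X')=k\ge1$.

\emph{Step 1: elimination of the revealed vertices.}
Let $Y$ be the set of free points of $X'$, and put $U=X'\setminus Y$. The
set $U$ is the union of the mutually unlinked blocks $X$ and $X(Z')$, for
$Z'\subset Z_{w-1}\setminus Z_0$. Moreover, $\partial U\subset Y$, and
$D_{X'}$ is supported on $\partial X(Z_{w-1})\subset Y$.

Write the block of $K$ between $U$ and $Y$ as $D_U^{1/2}B$, where $B$
vanishes in the rows where $D_U$ does. By Cauchy--Schwarz, (P3), and (P4),
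we have $\|B\|^2\le4M$. By Lemma~\ref{lem:index}(ii),
$\sG_U=\sG'+\sG''$, where $\sG'$ is block diagonal with norm at most
$E^{-1/2}$, and $\sG''$ has rank $k$ and is supported on $X$. The Schur
complement of $K^\pm_{X'}$ onto $Y$ is therefore $T^\pm-\Pi$, where
\[
 T^\pm=K_Y\pm\sqrt E\,D_{X'}-B^{\mathsf T}\sG'B,\qquad
 \Pi=B^{\mathsf T}\sG''B.
\]
The matrix $\Pi$ has rank at most $k$ and is supported on $\partial X$.
Only $K_Y$ depends on the unrevealed switches. Additivity of inertia gives
\begin{equation}\label{eq:inertia}
 n(X')=\nu(T^--\Pi)-\nu(T^+-\Pi).
\end{equation}
Write $T^\pm=E(\Id-R^\pm)$. For every state of the switches,
\begin{equation}\label{eq:theta}
 \|R^\pm\|\le\frac{3M+M\sqrt E+4ME^{-1/2}}{E}\le\theta:=E^{-1/4}\le\frac1{11}.
\end{equation}
In particular, $T^\pm>0$.

\emph{Step 2: a scalar condition.}
By \eqref{eq:inertia}, $n(X')=k$ requires $\nu(T^--\Pi)=k$ and
$\nu(T^+-\Pi)=0$. This is impossible unless $\Pi$ has $k$ positive
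eigenvalues. We may thus assume that $\Pi=\Phi\Phi^{\mathsf T}$, where
$\Phi$ has $k$ independent columns supported on $\partial X$.

For $T>0$, the number $\nu(T-\Phi\Phi^{\mathsf T})$ is the number of
eigenvalues of $\Phi^{\mathsf T}T^{-1}\Phi$ greater than $1$. Hence
$n(X')=k$ implies
\[
 \Phi^{\mathsf T}(T^+)^{-1}\Phi\le\Id<\Phi^{\mathsf T}(T^-)^{-1}\Phi .
\]
Let $f\ne0$ be the first column of $\Phi$. It does not depend on the
unrevealed switches. With $\gamma^\pm=\ip f{(T^\pm)^{-1}f}$, we obtain
$\gamma^+\le1<\gamma^-$.

\emph{Step 3: the outer boundary has little effect.}
Let $u\in Y\cap X(Z_i)$, $1\le i\le w-2$, and suppose that
$R^\pm_{uu'}\ne0$ with $u'\ne u$. Either $u$ and $u'$ are linked, or both
are linked to one block of $U$. In the second case this block is contained
in $X(Z_i)$, by Lemma~\ref{lem:clusters}(i) applied to $\cZ\cup Z_i$. In
both cases $u'\in X(Z_{i+1})$, by \eqref{eq:layers}.

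Since $f$ is supported in $X(Z_1)$, the vector $(R^\pm)^jf$ vanishes on
$\partial X(Z_{w-1})$ for $j\le w-2$. Put
\[
 g^\pm=E(T^\pm)^{-1}f=\sum_{j\ge0}(R^\pm)^jf .
\]
Its norm on $\partial X(Z_{w-1})$ is at most $2\theta^{w-1}\|f\|$. The
resolvent identity gives
\[
 \gamma^--\gamma^+=2E^{-3/2}\ip{g^-}{D_{X'}g^+}
 \le8ME^{-3/2}\theta^{2w-2}\|f\|^2\le E^{-w/2}\|f\|^2=:\eta .
\]
Thus $n(X')=k$ implies that $\sigma$ belongs to
$\mathcal A=\{\sigma:1-\eta<\gamma^+(\sigma)\le1\}$.

\emph{Step 4: changing one switch.}
Let $N=|\partial X|$. For each $u\in\partial X$, fix an unrevealed switch
$v(u)$ with $u\in V_{v(u)}$, using Lemma~\ref{lem:clusters}(ii). Choose
$u$ independently of $\sigma$ with probability $f(u)^2/\|f\|^2$, and write
$v=v(u)$.

By \eqref{eq:theta}, $\|g^+-f\|\le\|f\|/10$ for every $\sigma$. Hence
$|g^+(u)|<|f(u)|/2$ has probability at most $4/100$. Also,
$f(u)^2<\|f\|^2/(20N)$ has probability at most $1/20$. Since
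$\PP\{\sigma_v=0\}\ge1/2$, the event
\begin{equation}\label{eq:goodu}
 \sigma_v=0,\qquad g^+(u)^2\ge\frac{\|f\|^2}{80N}
\end{equation}
has probability at least $2/5$.

Let $\sigma^v$ be obtained by setting $\sigma_v=1$. On \eqref{eq:goodu},
(P3) gives
$T^+(\sigma^v)\le T^+(\sigma)-E^{-1}\delta_u\delta_u^{\mathsf T}$. Insert
$h=g^+(\sigma)/E$ in the variational formula
$\ip f{T^{-1}f}=\max_h(2\ip fh-\ip h{Th})$. This yields
\[
 \gamma^+(\sigma^v)-\gamma^+(\sigma)\ge E^{-3}g^+(u)^2
 \ge\frac{\|f\|^2}{80NE^3}\ge\eta,
\]
where the last inequality follows from $w\ge8+\log_2N$. Consequently
$\sigma$ and $\sigma^v$ cannot both belong to $\mathcal A$. By (P1),
$\PP\{\sigma_v=0,\ \sigma^v\notin\mathcal A\}\le p^{-1}\PP(\mathcal A^c)$.
Therefore $2/5\le(1+p^{-1})\PP(\mathcal A^c)$, and
$\PP(\mathcal A^c)\ge p/5$.
\end{proof}

\section{The multiscale construction}\label{sec:msa}
We now reveal switches around the resonant regions, treating small regions
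first. For a large integer $\ell_0$, put
\[
 \ell_{j+1}=\ell_j^{\,d+11},\qquad
 q_j=\exp\bigl(-\ell_j^{1/(d+11)}\bigr),\qquad
 a_j=(\ell_0+20)\prod_{i<j}(1+\ell_i^{-1}).
\]
We have $a_j\le2\ell_0$ when $\ell_0$ is large.

\begin{proposition}\label{prop:msa}
For sufficiently large $\ell_0$, and then sufficiently large $E_0$, there
are random sets $\cD=\cZ_0\subset\cZ_1\subset\cdots\subset\Z^d$ with the
following properties. Each $\cZ_j$ is the disjoint union of a
\emph{closed} part $\cC_j$ and an \emph{open} part $\cO_j$, both unions of
components. Let $\cF_j$ be generated by $\cG$, the set $\cZ_j$, and the
states of the switches in $\cZ_j$.
\begin{enumerate}[label=\textup{(M\arabic*)}]
\item The sets $\cC_j$ and $\cO_j$ are $\cF_j$-measurable. Given $\cF_j$,
the switches outside $\cZ_j$ are independent, with laws as in
\textup{(P1)}.
\item Every component $Z$ of $\cC_j$ has diameter at most $\ell_j$ and
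satisfies $n(X(Z))=0$.
\item If $F\subset\Z^d$ is a deterministic finite set with mutual
distances greater than $10\ell_j$, then
$\PP\{F\subset\cO_j\}\le q_j^{|F|}$.
\item If a chain from $z$ to $z'$ has $h$ entries outside $\cC_j$, then
$|z-z'|_\infty\le a_jh+\ell_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the initial scale.}
Declare a component $Z$ of $\cD$ closed if its diameter is at most
$\ell_0$ and $n(X(Z))=0$. Then (M1) and (M2) hold. A chain with $h$
entries outside $\cC_0$ has at most $h+1$ runs inside $\cC_0$, each
contained in one component. Its displacement is at most
$(h+1)\ell_0+20h$, which is (M4).

Suppose that $Z$ has diameter at most $\ell_0$ and that each cell of
$B_1(Z)$ contains at most $\ell_0$ points of $\cP$. By (P2), a point of
$X(Z)$ that is not exposed has degree at most $\ell_0(\ell_0+3)^d$. By
(P3) and (P4), $K^-_{X(Z)}$ is then diagonally dominant and positive once
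$E_0$ is large in terms of $\ell_0$. Hence $Z$ is closed.

It follows that $z\in\cO_0$ implies one of two events. Either a chain of
distinct cells of $\cD'$ starts at $z$ and has $m=\lceil\ell_0/20\rceil$
steps, or a cell of $B_{\ell_0+1}(z)$ contains more than $\ell_0$ points.
There are at most $21^{dm}$ such chains. Each contains at least $m/13^d$
cells at mutual distance at least $7$, and these belong to $\cD'$
independently. By \eqref{eq:delta}, the first event has probability at
most $e^{-m}$. The second has probability at most $e^{-\ell_0}$ for large
$\ell_0$. Both depend only on $\cP$ in $B_{2\ell_0}(z)$. This proves (M3)
for $j=0$.

\emph{Step 2: the next scale.}
Write $\ell=\ell_j$, $\ell'=\ell_{j+1}$, and $R=\ell^{d+9}$. Divide
$\cO_j$ into \emph{classes}, connected by steps of length at most $R$.
Each class is a union of components. Call a class \emph{small} if it is
covered by $\ell$ lattice balls of radius $10\ell$. Its diameter is then
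at most $2\ell^{d+10}$.

Apply $\ell^{d+3}$ \emph{rounds}, each of $\ell$ growth steps, to every
small class $Z$, and call the result $\widehat Z$. As long as only closed
components are absorbed, a step advances by at most $\ell+13\le2\ell$.
Since other classes are more than $R$ away, induction shows that no other
open component is reached and that $\widehat Z\subset B_{2\ell^{d+5}}(Z)$.
Thus $\widehat Z$ has diameter at most $\ell'$. It is covered by at most
$\ell$ balls of radius $3\ell^{d+5}$, which we call \emph{large balls}. We
choose them so that large balls of different classes are at least $R/2$
apart.

Let $\cZ_{j+1}$ be the union of $\cZ_j$ and all the sets $\widehat Z$. It
is $\cF_j$-measurable. Declare the components of $\widehat Z$ closed if
$n(X(\widehat Z))=0$. Otherwise declare them open, and say that $Z$
\emph{fails}. All other components keep their status. Then (M1) holds, and
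(M2) follows from Lemmas~\ref{lem:index}(i) and~\ref{lem:clusters}(i).

For a small class, Lemma~\ref{lem:index}(ii), Lemma~\ref{lem:clusters},
and (P4) give
\[
 n(X(Z))\le\operatorname{rank}D_{X(Z)}\le M|\partial X(Z)|
 \le M^2\ell(20\ell+5)^d\le\ell^{d+2}.
\]
During its growth the boundary has at most $M\ell(6\ell^{d+5}+5)^d$
points. Proposition~\ref{prop:shell} therefore applies to each round, with
$w=\ell$ and with $\cZ$ equal to the union of $\cZ_j$ and the region grown
so far. The index never increases. While it is positive, each round lowers
it with conditional probability at least $p/5$. Comparison with a binomial
variable and Chernoff's bound give
\begin{equation}\label{eq:fail}
 \PP\{Z\text{ fails}\mid\cF_j\}\le\exp(-p\ell^{d+3}/40)\le e^{-\ell^2}.
\end{equation}
Different classes use disjoint sets of switches, so their failures are
independent given $\cF_j$.

\emph{Step 3: sparseness.}
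A cell $z\in\cO_{j+1}$ lies either in a class that is not small, or in
$\widehat Z$ for a failing class $Z$. In the first case, $\cO_j$ contains
$\ell$ cells in $B_{\ell'}(z)$ with mutual distances greater than
$10\ell$. To find them, start with $z$. As long as fewer than $\ell$ cells
have been chosen, their $10\ell$-balls do not cover the class. By
connectedness, an uncovered cell of the class lies within distance
$R+10\ell$ of a chosen one, and we choose it next.

Let $F$ have mutual distances greater than $10\ell'$. Split it into the
subsets $F_1$ and $F_2$ of cells in the two cases. The cells found near
different elements of $F_1$ are mutually separated. Different elements of
$F_2$ require different failing classes, each meeting the corresponding
ball $B_{\ell'}(z)$. Apply \eqref{eq:fail} conditionally on $\cF_j$, and
then (M3) at level $j$. Summing over the splittings gives
\[
 \PP\{F\subset\cO_{j+1}\}\le
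 \Bigl(\bigl((3\ell')^dq_j\bigr)^\ell+(3\ell')^de^{-\ell^2}\Bigr)^{|F|}
 \le e^{-\ell|F|}=q_{j+1}^{|F|}
\]
for large $\ell_0$.

\emph{Step 4: lengths of chains.}
Consider a chain from $z$ to $z'$ with $h$ entries outside $\cC_{j+1}$.
Follow it until it first enters a large ball, jump to its last entry in
that ball, and continue in the same way. This produces distinct large
balls $B^1,\dots,B^m$. They separate $m+1$ possibly empty subchains that
avoid all large balls. Let $S$ be the sum of the displacements of these
subchains. Each jump, together with the steps into and out of its ball,
covers a distance of at most $\ell^{d+6}$. Hence
\[
 |z-z'|_\infty\le S+m\ell^{d+6}.
\]
Outside the large balls, $\cC_{j+1}$ is contained in $\cC_j$. Thus (M4) at
level $j$ gives $S\le a_jh+(m+1)\ell$.

At least $m/\ell-1$ of the subchains join balls of different classes, and
each of these has displacement at least $R/3$. Therefore
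$m\le\ell+3\ell S/R$. Substitution in the two preceding bounds yields
\[
 |z-z'|_\infty\le\frac{1+3\ell^{-2}}{1-3\ell^{-d-7}}\,(a_jh+2\ell^2)+\ell^{d+7}
 \le a_{j+1}h+\ell'.\qedhere
\]
\end{proof}

\section{Decay of the Green's function}\label{sec:green}
Index zero controls the Green's function on the boundary of a cluster. We
first show how integrality extends this control to the interior, and then
prove the fixed-energy estimate.

\subsection{An estimate for integer matrices}
\begin{lemma}\label{lem:integer}
Let $T$ be a symmetric integer matrix, and let $B$ be an integer matrix
with the same number of rows. Suppose that both have at most $n$ rows and
columns, and norm at most $2n$. Let $E\ge2$ not be an eigenvalue of $T$,
and let $\psi=(E-T)^{-1}B\phi$. If $|\phi|\le\mu$, and $|\psi|\le\mu$ at
the nonzero rows of $B$, then $\|\psi\|\le E^{8n^3}\mu$.
\end{lemma}
\begin{proof}
Let $O$ be the matrix obtained by stacking $B^{\mathsf T}T^j$ for
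$0\le j<n$. By the Cayley--Hamilton theorem, $\psi$ lies in the range of
$O^{\mathsf T}$. We may assume that $O\ne0$. The product of the nonzero
eigenvalues of $O^{\mathsf T}O$ is, up to sign, a coefficient of its
characteristic polynomial. It is therefore a positive integer. Since
$\|O\|\le(2n)^{n+1}$, the smallest nonzero singular value of $O$ is at
least $(2n)^{-n^2}$. Thus $\|\psi\|\le(2n)^{n^2}\|O\psi\|$.

Iterating $T\psi=E\psi-B\phi$ gives
\[
 B^{\mathsf T}T^j\psi=E^jB^{\mathsf T}\psi
       -\sum_{i<j}E^{j-1-i}B^{\mathsf T}T^iB\phi .
\]
Hence
\[
 \|O\psi\|\le(2n)^{n+3}E^n\bigl(\|B^{\mathsf T}\psi\|+\|\phi\|\bigr)
 \le(2n)^{n+5}E^n\mu .
\]
The conclusion follows from $2n\le E^n$.
\end{proof}

\subsection{The fixed-energy estimate}
Fix $\ell_0$ and $E_0$ as in Proposition~\ref{prop:msa}, and put
$m_L=\lfloor L/(25\ell_0)\rfloor$.

\begin{theorem}[Decay at a fixed energy]\label{thm:fixed}
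There are $\zeta_1\in(0,1)$ and $L_0$ such that the following holds for
every $L\ge L_0$ and every transcendental $E\ge E_0$. With probability at
least $1-\exp(-L^{\zeta_1})$,
\[
 |G_{\Lambda_L}(x,y;E)|\le E^{-m_L}
 \quad\text{for all }x,y\in\cP\cap\Lambda_L
 \text{ with }|z(x)-z(y)|_\infty\ge L/2 .
\]
\end{theorem}
\begin{proof}
Let $J$ be maximal with $\ell_J\le L^{1/(6d+12)}$, and write $\ell=\ell_J$
and $\cZ=\cZ_J$. Then $\ell$ is at least a fixed positive power of $L$. By
(M3) and the Poisson tail bound, the following event has probability at
least $1-\exp(-L^{\zeta_1})$: no cell of $B_{2L}(0)$ belongs to $\cO_J$ or
contains more than $\ell$ points. We work on this event.

\emph{Step 1: free points.}
Partition $V$ into \emph{pieces}, namely the free points and the nonempty
sets $X(Z)$ for the components $Z$ of $\cZ$. These components are closed,
so every piece has index zero.

Let $D$ and $\sG$ be the direct sums of $D_X$ and $\sG_X$ over the pieces.
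Then $\|\sG\|\le E^{-1/2}$ by Lemma~\ref{lem:index}(ii). The part of $K$
joining different pieces can be written as $D^{1/2}\tau D^{1/2}$, with
$\|\tau\|\le2$ by Cauchy--Schwarz. The resolvent identity gives the
convergent series
\[
 D^{1/2}K^{-1}D^{1/2}=\sum_{i\ge0}(-\sG\tau)^i\sG .
\]
Let $u\ne u'$ be free. The $i$th term has a nonzero $(u,u')$ entry only if
a sequence of $i+1$ consecutively linked pieces joins $u$ to $u'$. Replace
each free point in this sequence by its cell, and each $X(Z)$ by a chain
inside $Z$. By (P2) and Lemma~\ref{lem:clusters}, this gives a chain from
$z(u)$ to $z(u')$ with at most $i+1$ entries outside $\cC_J$. By (M4),
$|z(u)-z(u')|_\infty\le2\ell_0(i+1)+\ell$.

If $|z(u)-z(u')|_\infty\ge L/2-2\ell-14$ and $L$ is large, only terms with
$i\ge L/(5\ell_0)$ contribute. Since $2E^{-1/2}\le E^{-1/4}$, we obtain
\begin{equation}\label{eq:free}
 |K^{-1}(u,u')|\le E^{-L/(20\ell_0)} .
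\end{equation}
Here we used that $D\ge1$ at $u$ and $u'$. If one of them has no links,
the left side is zero.

\emph{Step 2: arbitrary points.}
Call $x\in\cP\cap\Lambda$ \emph{remote} if $z(x)\notin B_2(\cZ)$. All
points of $V$ in $B_1(z(x))$ are then free. By (P5), the bound
\eqref{eq:free} holds for $|G_\Lambda(x,y;E)|$ whenever $x$ and $y$ are
remote and their cells are at distance at least $L/2-2\ell-12$.

Suppose that $x$ is not remote. Then $z(x)\in B_2(Z)$ for a closed
component $Z$. Let $\Xi$ be the set of points of $\cP\cap\Lambda$ in
$B_3(Z)$. By (P2), an edge from $\Xi$ to another point of $\cP\cap\Lambda$
joins cells at distances $3$ and $4$ from $Z$. Both its endpoints are
remote, and their cells are within distance $\ell+6$ of $z(x)$.

All neighbours of $\Xi$ lie in $B_4(Z)$, which contains at most
$n=\ell^{d+2}$ points. For $y\notin\Xi$, the function
$\psi=G_\Lambda(\cdot,y;E)$ satisfies $(E-H_\Lambda)\psi=0$ on $\Xi$.
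Apply Lemma~\ref{lem:integer} with $T=H_\Xi$, and with $B$ the block of
$H_\Lambda$ between $\Xi$ and its outer neighbours. Since
$n^3\le\sqrt L$, it gives
\[
 |G_\Lambda(x,y;E)|\le E^{8\sqrt L}\max_{x'}|G_\Lambda(x',y;E)|,
\]
where $x'$ ranges over the endpoints just described. By symmetry the same
argument applies in the second variable. For cells at distance at least
$L/2$ we conclude that
\[
 |G_\Lambda(x,y;E)|\le E^{16\sqrt L-L/(20\ell_0)}\le E^{-m_L}
\]
when $L$ is large.
\end{proof}

\part{Localisation}\label{part:loc}

\section{Spectral and dynamical localisation}\label{sec:loc}
We pass from Theorem~\ref{thm:fixed} to an estimate that holds at all
energies at once, and from there to the correlator \eqref{eq:Q}.

\subsection{The localisation theorem}
\begin{theorem}[Localisation in the spectral tails]\label{thm:main}
Let $d\ge2$, and let $H$ be one of the operators \eqref{eq:H}. There are
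positive constants $E_0,c,\zeta,r_0$, depending only on $d$, with the
following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $z,z'\in\R^d$ with $r=|z-z'|_\infty\ge r_0$. With probability at
least $1-\exp(-r^\zeta)$,
\begin{equation}\label{eq:main}
 Q(x,y;E)\le E^{-cr}
\end{equation}
for all $E\ge E_0$ and all $x,y\in\cP$ with $x\in z+[0,1)^d$ and
$y\in z'+[0,1)^d$.
\item Almost surely, the spectrum of $H$ in $(E_0,\infty)$ is nonempty and
pure point. The eigenspace of each eigenvalue $E>E_0$ has an orthonormal
basis of functions satisfying $|\psi(y)|\le C_\psi E^{-c|y|_\infty}$.
\item For every $q>0$,
\[
 \EE\sum_{x\in\cP\cap[0,1)^d}\ \sup_{t\in\R}\ \sum_{y\in\cP}|y|^q
 \bigl|\ip{\delta_y}{e^{-itH}\one_{(E_0,\infty)}(H)\delta_x}\bigr|^2<\infty .
\]
\end{enumerate}
\end{theorem}

\subsection{Elimination of the energy}
Let $z\in\R^d$ and $\Lambda=z+\Lambda_L$. Define $\Omega_z$ to be the
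event that $z+\Lambda_{2L}$ contains at most $L^{d+1}$ points of $\cP$,
and that every ball of radius $L/10$ inside this box has a point of $\cP$
in its interior. For large $L$, $\PP(\Omega_z^c)\le e^{-L}$. On
$\Omega_z$, all witnesses at points of $\Lambda$ have radius less than
$L/10$. The edges meeting $\Lambda$ then have length less than $L/5$ and
are determined by $\cP\cap(z+\Lambda_{2L})$.

Regard $G_\Lambda(x,y;\cdot)$ as a rational function in lowest terms, with
modulus $\infty$ at its poles. On $\Omega_z$, let $\fB_z$ be the set of
$E>E_0$ such that
\[
 |G_\Lambda(x,y;E)|>E^{-m_L}\quad\text{for some }x\in z+[0,1)^d
 \text{ and }y\in\Lambda\setminus(z+\Lambda_{\lceil L/2\rceil}).
\]
Off $\Omega_z$, put $\fB_z=\varnothing$.

\begin{lemma}\label{lem:twobox}
If $L$ is large and the boxes $z+\Lambda_{2L}$ and $z'+\Lambda_{2L}$ are
disjoint, then
\[
 \PP\{\fB_z\cap\fB_{z'}\ne\varnothing\}\le2L^{3d+4}\exp(-L^{\zeta_1}).
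\]
\end{lemma}
\begin{proof}
The sets $\fB_z$ and $\fB_{z'}$ are independent. For each pair $x,y$, the
defining inequality says that a polynomial in $E$ of degree at most
$2L^{d+1}+2m_L$ is positive. Each set is therefore a union of at most
$L^{3d+4}$ open intervals.

Say that a set \emph{contains $a+$} if it contains $(a,a+s)$ for some
$s>0$. Fix $a\ge E_0$, and choose transcendental numbers
$E_i\downarrow a$. By stationarity, Theorem~\ref{thm:fixed}, and Fatou's
lemma,
\[
 \PP\{\fB_{z'}\text{ contains }a+\}
 \le\liminf_i\PP\{E_i\in\fB_{z'}\}\le\exp(-L^{\zeta_1}).
\]
If two open intervals meet and $a$ is the larger of their left endpoints,
both contain $a+$. Thus, if $\fB_z$ and $\fB_{z'}$ meet, one of them
contains $a+$ for a left endpoint $a$ of a component of the other.
Condition on the latter set and sum over its left endpoints.
\end{proof}

\subsection{Correlators, spectrum, and dynamics}
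\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Finite matrices.}
Put $L=\lfloor r/6\rfloor$. The boxes $z+\Lambda_{2L}$ and
$z'+\Lambda_{2L}$ are disjoint. Fix $\zeta<\zeta_1$. By
Lemma~\ref{lem:twobox}, the event
\begin{equation}\label{eq:event}
 \Omega_z\cap\Omega_{z'}\cap\{\fB_z\cap\fB_{z'}=\varnothing\}
\end{equation}
has probability at least $1-\exp(-r^\zeta)$ for large $r$.

On this event, let $T$ be any finite symmetric matrix whose rows at the
points of $z+\Lambda_L$ and $z'+\Lambda_L$ are those of $H$. Write
$P_\lambda$ for its eigenprojections, and put $\Lambda=z+\Lambda_L$. For
$x,y$ as in (a) and nonreal $s$, the resolvent identity reads
\[
 (s-T)^{-1}(x,y)=\sum_{u\in\Lambda,\ u'\notin\Lambda}
 G_\Lambda(x,u;s)\,T_{uu'}\,(s-T)^{-1}(u',y).
\]
There are at most $L^{2d+2}$ pairs with $T_{uu'}\ne0$. For each of them,
$|T_{uu'}|=1$ and $u\notin z+\Lambda_{\lceil L/2\rceil}$.

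Let $\lambda>E_0$ be an eigenvalue of $T$ with $\lambda\notin\fB_z$. The
functions $G_\Lambda(x,u;\cdot)$ in the sum have no pole at $\lambda$,
even if $\lambda$ is an eigenvalue of $H_\Lambda$. Taking residues gives
\[
 |P_\lambda(x,y)|\le\lambda^{-m_L}\sum_{u\in\Lambda,\ u'\notin\Lambda}
 |T_{uu'}|\,|P_\lambda(u',y)| .
\]
If $\lambda\in\fB_z$, then $\lambda\notin\fB_{z'}$, and we use the same
bound with the roles of $x$ and $y$ exchanged. By Cauchy--Schwarz,
$\sum_\lambda|P_\lambda(u',y)|\le1$. Hence, for all $E\ge E_0$,
\begin{equation}\label{eq:finiteQ}
 \sum_{\lambda>E}|P_\lambda(x,y)|\le2L^{2d+2}E^{-m_L}\le E^{-cr},
\end{equation}
where $c=1/(200\ell_0)$ and $r$ is large.

\emph{Infinite volume.}
Apply \eqref{eq:finiteQ} to $T=H_{\Lambda_n}$ and let $n\to\infty$. These
matrices, extended by zero, converge to $H$ on the finitely supported
functions, which form a core by Proposition~\ref{prop:sa}. They therefore
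converge in the strong resolvent sense, and $f(H_{\Lambda_n})\to f(H)$
strongly for $f\in C_c(\R)$; see \cite[Section~6.6]{Te}. This proves (a).

\emph{Spectrum.}
By the Borel--Cantelli lemma, almost surely, for each $z\in\Z^d$ the bound
\eqref{eq:main} holds for all but finitely many $z'\in\Z^d$. The number of
points in the cell $z'$ grows at most polynomially. Thus
$\sum_yQ(x,y;E_0)^2<\infty$ for every $x$. The orbit
$e^{-itH}\one_{(E_0,\infty)}(H)\delta_x$, $t\in\R$, is consequently
precompact. By the RAGE theorem \cite[Section~5.2]{Te}, a vector with
precompact orbit lies in the pure point subspace. Since the $\delta_x$ are
total, the spectrum in $(E_0,\infty)$ is pure point. It is nonempty by
Proposition~\ref{prop:sa}.

For an eigenvalue $E>E_0$ we have
$|\ip{\delta_y}{\one_{\{E\}}(H)\delta_x}|\le Q(x,y;E')$ whenever
$E_0\le E'<E$. Letting $E'\uparrow E$ shows that
$\one_{\{E\}}(H)\delta_x$ decays as stated in (b). These vectors span a
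dense subspace of the eigenspace. Gram--Schmidt orthonormalisation uses
only finite linear combinations, so it preserves the decay.

\emph{Dynamics.}
Let $N_z$ be the number of points in the cell $z$, and let $x$ lie in the
cell $0$. The sum of the squared matrix elements in (c) over $y$ in the
cell $z$ is always at most $1$. On the event in (a) it is at most
$N_zE_0^{-2c|z|_\infty}$, uniformly in $t$. Multiply by
$N_0(|z|+\sqrt d)^q$, take expectations using Cauchy--Schwarz, and sum
over $z$. This proves (c).
\end{proof}

\section{Localisation in finite samples}
The estimate \eqref{eq:finiteQ} involves only two boxes, so it also
applies with periodic boundary conditions. Take a Poisson process of
intensity $\rho$ on the torus $\R^d/t\Z^d$. Join two distinct points if
some of their lifts are adjacent in the periodic configuration. Define
$H^{(t)}$ by \eqref{eq:H}, and let $P_\lambda$ be its eigenprojections.
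Write $r(x,y)$ for the torus distance in the maximum norm.

\begin{theorem}[Simultaneous localisation of the tail modes]\label{thm:torus}
For every $k>0$ and all sufficiently large $t$, the following holds with
probability at least $1-t^{-k}$. For every eigenvalue $\lambda>E_0$ of
$H^{(t)}$,
\[
 |P_\lambda(x,y)|\le\lambda^{-c(r(x,y)-2)}
 \quad\text{whenever }r(x,y)\ge(\log t)^{2/\zeta}.
\]
In particular, let $N$ be the number of points, let $\lambda$ be simple,
and let its normalised eigenvector $\psi$ have maximal modulus at $x$.
Then $|\psi(y)|\le\sqrt N\,\lambda^{-c(r(x,y)-2)}$ at these distances.
\end{theorem}
\begin{proof}
Cover the torus by $\lceil t\rceil^d$ unit cubes. Consider two of them
whose corners $z,z'$ are at distance $r\ge(\log t)^{2/\zeta}-2$, and put
$L=\lfloor r/6\rfloor$. Since $r\le t/2$, the boxes $z+\Lambda_{2L}$ and
$z'+\Lambda_{2L}$ embed disjointly in the torus. They carry independent
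Poisson processes, so the event \eqref{eq:event} has the same probability
as before. On that event the relevant rows of $H^{(t)}$ are determined
inside the two boxes, and the proof of \eqref{eq:finiteQ} applies with
$T=H^{(t)}$. A union bound over pairs of cubes gives the first assertion.
The second follows from $|\psi(x)|\ge N^{-1/2}$.
\end{proof}

\section{Concluding remarks}
Random connectivity alone localises the spectral tails of the
Poisson--Delaunay graph in every dimension $d\ge2$. Localisation holds
spectrally and dynamically on a half-line of energies, with a decay length
of order at most $1/\log E$. The specific geometry enters through
Lemma~\ref{lem:stable} and the locality of witnesses. The later steps use
the resulting switches and the integrality of the matrix.

The threshold $E_0$ comes from a compactness argument, and we give no
numerical value for it. We have not determined the spectrum as a set or
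the multiplicities of the eigenvalues. In an eigenspace of infinite
dimension, exponential decay is asserted only for a basis. The spectral
type in $[-E_0,E_0]$ is not addressed. In particular, complete
localisation for $d=2$ and the extended states for $d=3$, both predicted
in \cite{PCSV}, remain open.

\end{document}
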